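# Robust Regression under Arbitrary Designs in Polynomial Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Minimum distance estimators for regression are robust whatever the distribution of the covariates, but they are defined by non-convex problems for which no efficient algorithm is known. The estimators known to be computable either need a well-behaved design or are tied to a particular model. In this paper we remove this conflict for every single-index model with monotone likelihood ratio, a class that contains the usual generalized linear models. Each response may be replaced, with probability at most $\epsilon$, by an arbitrary value. We construct an estimator, computable in time polynomial in the sample size $n$ and the dimension $d$, whose total variation error is of the minimax order $\epsilon+\sqrt{d/n}$, up to a logarithmic factor in the second term. The design is arbitrary, $\epsilon$ need not be known, and the norms of the parameter and of the covariates enter only through their logarithms. As a by-product, we learn halfspaces under Massart noise from a number of examples that is linear in the dimension and logarithmic in the inverse margin.

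## 1 Introduction

A general method for robust regression should have three properties. It should apply to many models, its guarantee should not depend on how the covariates are distributed, and one should be able to compute it.

The statistical literature has obtained the first two. Following Huber (1964), bounded influence estimators were built for generalized linear models (Cantoni and Ronchetti, 2001). Non-asymptotic guarantees under arbitrary designs hold for $\rho$-estimators (Baraud and Chen, 2024) and for related procedures based on tests (Baraud, 2021, 2024). Alquier and Gerber (2024) proposed to minimize a maximum mean discrepancy (MMD), which makes sense in any regression model. They left open the dependence of the error on the dimension, as well as the case of unbounded covariates. All these non-asymptotic results concern exact solutions of non-convex problems. For the MMD, optimization guarantees are a subject of current research (Kang et al., 2026).

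In machine learning, polynomial-time estimators are available when the covariates are Gaussian or satisfy moment and conditioning assumptions (Prasad et al., 2020; Awasthi et al., 2022; Diakonikolas et al., 2023). Much less is known without such assumptions. The closest work to ours is that of Chen et al. (2021), who treat the linear model under Huber contamination of the responses. They bound the squared prediction error, with remainder terms polynomial in the norm of the parameter, and they show that fixed convex losses fail. The same contamination model is studied for noiseless ReLU regression by Diakonikolas, Park and Tzamos (2021), and for Gaussian designs by Diakonikolas et al. (2026). For binary responses it is called Massart noise, and there are efficient methods to control the misclassification error (Diakonikolas et al., 2019; Chen et al., 2020; Chandrasekaran et al., 2024). To our knowledge, no polynomial-time method was known to estimate even a logistic regression at a near-optimal rate under an arbitrary design.

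In this paper we give such a method for all single-index models with monotone likelihood ratio. With probability $1-\delta$, its total variation error is at most a universal constant times
$$
\epsilon+\sqrt{d\,\Gamma\log(2/\delta)/n},
$$
where $\Gamma$ is the logarithm of $n$ times the scale of the problem (Corollary 1). This follows from an oracle inequality for a sequential estimator, which only needs to simulate from the model and allows the covariates to depend on the past (Theorem 1).

The sequential estimator is the mean of a log-concave distribution updated by exponential weights. Prior mass bounds for exponential weights are classical (Catoni, 2004). Log-concavity has been used to make them tractable by Kalai and Vempala (2002), by Foster et al. (2018) and, with corrupted binary feedback, by Paes Leme et al. (2022). We also borrow two ideas from the literature on noisy halfspaces. One is to let the loss keep decreasing on the correct side of the boundary (Bylander, 1994; Diakonikolas et al., 2019). The other is to divide it by the current margin (Chen et al., 2020; Diakonikolas and Zarifis, 2024; Chandrasekaran et al., 2024). What is new is a loss with these features in every monotone model, whose scale is set by the spread of the current distribution and by the flatness of the model around the prediction.

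Our setting is narrower than that of Alquier and Gerber (2024), who allow any model and let an adversary choose which observations to corrupt. We explain in Section 4.4 why neither generalization is possible in polynomial time, under standard complexity assumptions.

Throughout this work $C$ denotes a universal constant whose value may change, $\|\cdot\|$ is the Euclidean norm, $B(r)$ is the centred ball of radius $r$ in $\mathbb R^d$, and $\operatorname{sign}(0)=0$. We write $\mathrm{TV}$ for the total variation distance and $\mathrm{KL}$ for the Kullback–Leibler divergence. Running times count arithmetic operations and oracle calls. All proofs are in the Appendix.

## 2 Rank discrepancies and log-concave updates: Background and new results

### 2.1 A rank discrepancy

Let $(P_u)_{u\in\mathbb R}$ be a family of distributions on $\mathbb R$. We consider two assumptions, the second of which implies the first.

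**Assumption 1.** For every $y$, the map $u\mapsto P_u\{(y,\infty)\}$ is non-decreasing.

**Assumption 2.** For all $u\ge v$, the distributions $P_u$ and $P_v$ have densities with respect to some $\sigma$-finite measure such that $p_u(y)p_v(y')\ge p_u(y')p_v(y)$ whenever $y\ge y'$.

Assumption 2 holds for every one-parameter exponential family with an increasing link. This covers the Gaussian, logistic, probit and Poisson models, and the Gamma, negative binomial and Beta models with a given dispersion. It also holds for the Tobit model and for location families with a log-concave density. Assumption 1 holds for every location family.

For two distributions $P$ and $Q$ on $\mathbb R$, the Mann–Whitney discrepancy is
$$
\Delta(P,Q)=\mathbb E\operatorname{sign}(Y-Y'),\qquad (Y,Y')\sim P\otimes Q .
$$

**Lemma 1.** *(a) We have $\Delta(Q,Q)=0$ and $|\Delta(P,Q)-\Delta(P',Q)|\le 2\,\mathrm{TV}(P,P')$.*

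*(b) Under Assumption 1, the map $u\mapsto\Delta(P_u,Q)$ is non-decreasing.*

*(c) Under Assumption 2, $\mathrm{TV}(P_u,P_v)\le|\Delta(P_u,P_v)|$ for all $u$ and $v$.*

### 2.2 Exponential weights with normalized losses

Let $\mu$ be a log-concave probability density on $\mathbb R^d$ and let $x\ne0$. For $\theta\sim\mu$, let $\bar m$ and $\bar\sigma$ be the mean and the standard deviation of $U=\langle\theta,x\rangle$. This variable is log-concave, and therefore (Lovász and Vempala, 2007, Lemmas 5.5 and 5.7)
$$
\text{its density is at most }1/\bar\sigma,\qquad \mathbb P(|U-\bar m|>v\bar\sigma)\le e^{1-v}\quad(v>0). \tag{1}
$$
If a variable has a density bounded by $H$, its mean distance to any point is at least $\int_0^{1/(2H)}(1-2Hv)\,dv=1/(4H)$. Hence
$$
\mathbb E|U-m|\ge\bar\sigma/4\quad\text{for all }m\in\mathbb R. \tag{2}
$$

We call a convex function $\ell:\mathbb R\to\mathbb R$ *normalized for* $(\mu,x)$ if it is $(64/\bar\sigma)$-Lipschitz and $|\ell(\bar m)|\le2$.

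**Lemma 2.** *Let $\ell$ be normalized for $(\mu,x)$, let $0<\eta\le1/256$, and let $\mu^+(\theta)\propto\mu(\theta)\exp\{-\eta\ell(\langle\theta,x\rangle)\}$. Then $\mu^+$ is log-concave, and there are universal constants $C_0,c_0>0$ such that the following hold.*

*(a) For every compactly supported distribution $\rho$,*
$$
\mathrm{KL}(\rho\|\mu^+)\le \mathrm{KL}(\rho\|\mu)-\eta\big\{\mathbb E_\mu\ell(\langle\theta,x\rangle)-\mathbb E_\rho\ell(\langle\theta,x\rangle)\big\}+C_0\eta^2 .
$$

*(b) In every direction, the standard deviation of $\mu^+$ is at least $c_0$ times that of $\mu$.*

The remainder in (a) does not depend on the size of $x$ or on the diameter of the support of $\mu$. This is why no norm will appear polynomially in our bounds.

## 3 Regression with normalized losses

### 3.1 Set-up

We observe pairs $(X_t,Y_t)\in\mathbb R^d\times\mathbb R$, for $t=1,\dots,n$, and we model the distribution of $Y$ given $X=x$ by $P_{\langle\theta,x\rangle}$. The parameter belongs to a convex body $\Theta\subset B(R)$, on which a log-concave prior density $\pi$ is given. The procedure has one tuning parameter, a tolerance $\lambda\in(0,1]$, and we set $\eta=\lambda/256$.

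### 3.2 Definition of the sequential estimator

Let $\mu_1=\pi$. Round $t$ consists of the following steps.

1. Compute an approximation $\hat\theta_t\in\Theta$ of the mean of $\mu_t$. Then read $X_t$ and let $m=\langle\hat\theta_t,X_t\rangle$. If $X_t=0$, let $\ell_t=0$ and go to Step 5.

2. Let $\bar m$ and $\bar\sigma$ be as in Section 2.2 for the pair $(\mu_t,X_t)$. Compute an approximation $\sigma$ of $\bar\sigma/24$.

3. Let $q(u)=\Delta(P_u,P_m)$, and let $\hat q$ denote approximate values of $q$. For $j=0,1,\dots$, compute
$$
s_j=2^j\sigma,\qquad a_j=\hat q(m-s_j)+3\lambda,\qquad b_j=\hat q(m+s_j)-3\lambda .
$$
Stop at the first index $J$ such that $a_J\le b_J$ or $s_J\ge2R\|X_t\|$, and write $(s,a,b)=(s_J,a_J,b_J)$. If $a>b$, let $\ell_t=0$ and go to Step 5.

4. If $J=0$, let $\tau=(a+b)/2$ and $\kappa=(b-a)/2$. If $J\ge1$, let $\tau$ be the point of $[a,b]$ closest to $0$, and let $\kappa=0$. Read $Y_t$, draw $Y_t'\sim P_m$, and let
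$$
\ell_t(u)=\frac{(\tau-Z_t)(u-m)+\kappa|u-m|}{s},\qquad Z_t=\operatorname{sign}(Y_t-Y_t'). \tag{3}
$$

5. Let $\mu_{t+1}(\theta)\propto\mu_t(\theta)\exp\{-\eta\ell_t(\langle\theta,X_t\rangle)\}$.

We call the round *accurate* if $X_t=0$, or if
$$
|m-\bar m|\le\lambda\sigma,\qquad \bar\sigma/32\le\sigma\le\bar\sigma/16,\qquad |\hat q-q|\le\lambda\ \text{ at every point evaluated}. \tag{4}
$$

### 3.3 The effect of one observation

With a fixed convex loss, an outlier can penalize the true value of the linear predictor in proportion to its distance from the current prediction. If the model is flat between the two, clean observations give nothing in return.

Step 3 prevents this. It widens the window $[m-s,m+s]$ until the model varies across it by more than the contamination can explain. If the true value lies outside the window, the expected loss is then non-increasing in its direction, whatever the outliers do. If it lies inside, the contamination changes its loss by only $O(\lambda)$. The following lemma makes this precise, and is the core of the paper.

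**Lemma 3.** *Suppose that Assumption 1 holds and that round $t$ is accurate. If $X_t\neq0$, then $\ell_t$ is normalized for $(\mu_t,X_t)$. Let $P$ be any distribution on $\mathbb R$, and let $\bar\ell$ be the expectation of $\ell_t$ when $(Y_t,Y_t')\sim P\otimes P_m$. Then every $\theta^*\in\Theta$ with $\mathrm{TV}(P,P_{\langle\theta^*,X_t\rangle})\le\lambda$ satisfies*
$$
\mathbb E_{\mu_t}\bar\ell(\langle\theta,X_t\rangle)-\bar\ell(\langle\theta^*,X_t\rangle)\ \ge\ \tfrac12|\Delta(P,P_m)|-18\lambda .
$$

### 3.4 Computation of the estimator

Every $\mu_t$ is log-concave, so all the quantities above can be obtained by Monte Carlo.

**Proposition 1.** *Suppose that $B(r)\subset\Theta\subset B(R)$ and that $\pi\propto e^{-V}$ on $\Theta$, with $V$ convex and $\Lambda$-Lipschitz. Suppose that we can test membership in $\Theta$, evaluate $V$, and sample from $P_u$ for any $u$. Then the $n$ rounds can be carried out in time polynomial in $n$, $d$, $1/\lambda$, $\log(R/r)$ and $\log(2+\Lambda R)$. Whatever the data, all of them are accurate with probability at least $1-\lambda$.*

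From now on we assume that the estimator is implemented so that this probability bound holds.

## 4 Theoretical analysis

### 4.1 Set-up and summary of the main results

Let $\mathcal G_t$ be the $\sigma$-field generated by the past observations, by $X_t$, and by all the computations made before $Y_t$ and $Y'_t$ are drawn. Let $P_t^0$ be the conditional distribution of $Y_t$ given $\mathcal G_t$. The simulated value $Y'_t$ is conditionally independent of $Y_t$.

**Definition 1.** The responses are an $\epsilon$-Huber contamination of the model at $\theta_0$ if, for every $t$,
$$
P_t^0=(1-\epsilon)P_{\langle\theta_0,X_t\rangle}+\epsilon Q_t
$$
for some $\mathcal G_t$-measurable distribution $Q_t$.

The outliers may thus depend on the covariates, on the past and on the state of the algorithm. The probability of contamination may also vary, as long as it stays below $\epsilon$.

Section 4.2 bounds the prediction error of the sequential estimator along any sequence of covariates. Section 4.3 turns it into a single tuning-free estimator for random designs, and Section 4.4 discusses optimality. Section 4.5 treats halfspaces.

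### 4.2 Non-asymptotic bounds for the sequential estimator – Arbitrary design

Here the covariates may be fixed, random, or chosen as functions of the past.

**Theorem 1.** *Suppose that Assumption 1 holds. Let $\Theta_0\subset\Theta$ be a non-random measurable set such that, almost surely,*
$$
\mathrm{TV}(P_t^0,P_{\langle\theta,X_t\rangle})\le\lambda\quad\text{for all }\theta\in\Theta_0\text{ and all }t\le n .
$$
*Then*
$$
\frac1n\sum_{t=1}^n\mathbb E\big|\Delta(P_t^0,P_{\langle\hat\theta_t,X_t\rangle})\big|\le C\Big\{\lambda+\frac{\log\{1/\pi(\Theta_0)\}}{n\lambda}\Big\}.
$$
*Under Assumption 2, the same bound holds with $\mathrm{TV}$ in place of $|\Delta|$.*

The theorem covers both contamination and misspecification. For example, suppose that Assumption 2 and Definition 1 hold, that $\mathrm{TV}(P_u,P_v)\le L|u-v|$, that $\|X_t\|\le b$ and that $\|\theta_0\|\le R/2$. Let $\pi$ be uniform on $B(R)$, and let $\Theta_0$ be the ball of radius $\min\{R/2,1/(nLb)\}$ around $\theta_0$. Then $\log\{1/\pi(\Theta_0)\}\le K:=d\log(2+nLbR)$. The choice $\lambda=\min\{1,\epsilon+1/n+\sqrt{K/n}\}$ gives
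$$
\frac1n\sum_{t=1}^n\mathbb E\,\mathrm{TV}\big(P_{\langle\theta_0,X_t\rangle},P_{\langle\hat\theta_t,X_t\rangle}\big)\le C\Big\{\epsilon+\sqrt{\frac{d\log(2+nLbR)}{n}}\Big\}.
$$
No condition is placed on the Gram matrix, on the leverages or on the dependence between the covariates.

### 4.3 Non-asymptotic bounds for a tuning-free estimator – Random design

Suppose now that the pairs $(X_i,Y_i)$ are i.i.d., and let $P^0=(P^0_x)_{x}$ be the conditional distribution of $Y$ given $X$. For two conditional distributions, let
$$
\mathcal R(Q,Q')=\mathbb E\,\mathrm{TV}(Q_X,Q'_X),
$$
which is the total variation distance between the corresponding joint distributions.

We allow $M$ candidate models. Model $j$ consists of a family $(P^j_u)$ satisfying Assumption 2 and of a prior $\pi_j$ as in Proposition 1. We assume that all these distributions have computable densities with respect to a common measure. Let
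$$
K_j(\lambda)=\mathbb E\Big[-\log\pi_j\Big\{\theta:\ \max_{i\le n}\mathrm{TV}\big(P^0_{X_i},P^j_{\langle\theta,X_i\rangle}\big)\le\lambda\Big\}\Big]\in[0,\infty].
$$

Given $\delta\in(0,1)$, let $k=\lceil\log_2(2/\delta)\rceil$ and assume that $n\ge4k$. The estimator $\hat P$ is built in three steps.

1. Form $k$ disjoint blocks of $T=\lfloor n/(2k)\rfloor$ observations.
2. For each block, each model and each $\lambda\in\{2^{-i}:0\le i\le\lceil\log_2n\rceil\}$, run the sequential estimator. Keep one of its $T$ iterates, chosen uniformly at random.
3. Select one of the fitted models using the remaining observations, by the minimum distance rule of Appendix F.1.

The result has the form $\hat P_x=P^{j}_{\langle\hat\theta,x\rangle}$ for some $j$, and by Proposition 1 it is computed in polynomial time.

**Theorem 2.** *For every distribution of $(X,Y)$, with probability at least $1-\delta$,*
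$$
\mathcal R(\hat P,P^0)\le C\min_{j\le M}\,\inf_{\lambda>0}\Big\{\lambda+\sqrt{\frac{kK_j(\lambda)}{n}}\Big\}+C\sqrt{\frac{\log(Mn/\delta)}{n}} .
$$

The following corollary is the result announced in the introduction. We write $P^\theta$ for $(P_{\langle\theta,x\rangle})_x$, and we let $L(u)$ be such that $\mathrm{TV}(P_u,P_v)\le L(u)|u-v|$ whenever $|u-v|\le1$.

**Corollary 1.** *Let $(P_u)$ satisfy Assumption 2, and suppose that $P^0_x=(1-\epsilon)P_{\langle\theta_0,x\rangle}+\epsilon Q_x$ for all $x$. Use this family with the uniform priors on $B(2^{2^j})$, for $0\le j\le\lceil\log_2n\rceil$. Then $\hat\theta$ is computed in time polynomial in $n$ and $d$, and with probability at least $1-\delta$,*
$$
\mathcal R(P^{\hat\theta},P^{\theta_0})\le C\epsilon+C\sqrt{\frac{d\,\Gamma\log(2/\delta)}{n}},
$$
*where*
$$
\Gamma=\mathbb E\log\big\{n(2+\|\theta_0\|)(1+S)\big\},\qquad S=\max_{i\le n}\big\{1+L(\langle\theta_0,X_i\rangle)\big\}\|X_i\| .
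$$

The estimator uses neither $\epsilon$, nor $\|\theta_0\|$, nor any information on the design. The function $L$ can be taken constant for the Gaussian, logistic, probit and Tobit models, and for the Gamma model with logarithmic link. For the Poisson model one can take $L(u)=e^{u+1}$, so that $\Gamma$ involves the logarithm of the largest mean count.

**Remark 1.** An unknown dispersion parameter is handled by letting $j$ run over a grid. For the Gaussian model, a geometric grid of ratio $1+1/n$ covers all standard deviations in $[e^{-n},e^n]$ with $O(n^2)$ points, and adds $O(1/n)$ to the error.

**Remark 2.** For any kernel bounded by one, the MMD is at most twice the total variation distance. Theorem 2 therefore bounds the loss used by Alquier and Gerber (2024) for all such kernels at once. It needs neither bounded covariates nor a conditional mean embedding operator.

### 4.4 Optimality of the rate and of the assumptions

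Let $h^2(P,Q)=\int(\sqrt{dP}-\sqrt{dQ})^2$. The next bound follows from standard arguments; its first term is obtained as in Chen et al. (2018).

**Proposition 2.** *Suppose that $\mathrm{TV}(P_u,P_0)\ge c_1u$ and $h(P_u,P_0)\le c_2u$ for all $u\in[0,u_1]$, where $c_1,c_2,u_1>0$. Let $n\ge d$, and let $X$ be uniform on the canonical basis. Then there is $c>0$, depending only on $(c_1,c_2,u_1)$, such that every estimator $\hat Q$ satisfies*
$$
\sup\ \mathbb E\,\mathcal R(\hat Q,P^{\theta_0})\ge c\big(\epsilon+\sqrt{d/n}\big).
$$
*The supremum is over $\theta_0\in[0,u_1]^d$ and over all $\epsilon$-Huber contaminations of the responses.*

In this example $\Gamma=O(\log n)$ for the generalized linear models listed in Section 2.1. At a fixed confidence level, Corollary 1 is therefore optimal up to a factor $\sqrt{\log n}$ in its second term.

Known hardness results show that our two structural restrictions cannot simply be removed.

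The first restriction is that the probability of contamination is bounded at every $x$. Guruswami and Raghavendra (2009) prove that, for all $\epsilon,\epsilon'>0$, it is NP-hard to find a halfspace agreeing with a fraction $1/2+\epsilon'$ of a set of labelled points of the hypercube, even when some halfspace agrees with a fraction $1-\epsilon$. Such a halfspace is approximated by a logistic model with $\log\|\theta_0\|$ polynomial in $d$. Hence, if Corollary 1 held when the probability of contamination is at most $\epsilon$ only on average over $x$, we would have $\mathrm{NP}=\mathrm{RP}$.

The second restriction is monotonicity. The Gaussian linear model with responses reduced modulo one is hard to learn even without contamination, assuming the quantum hardness of worst-case lattice problems (Bruna et al., 2021).

### 4.5 Halfspaces with Massart noise

For binary classification, a simpler loss gives the leading constant one, for every $\epsilon<1/2$. Let $Y_t\in\{-1,1\}$, let $\pi$ be uniform on $B(2)$, and replace Steps 1–4 by the following. Let $m$ and $s$ be the averages of $\langle\theta,X_t\rangle$ and of $|\langle\theta,X_t\rangle|$ over a Monte Carlo sample from $\mu_t$. Predict a random sign $\hat Y_t$ with mean $m/s$, and use the loss
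$$
\ell_t(u)=\{(1-2\epsilon)|u|-Y_tu\}/(2s).
$$

**Theorem 3.** *Let $\epsilon<1/2$ and $\gamma\in(0,1]$. Suppose that there is a unit vector $\theta_0$ such that, almost surely and for all $t$,*
$$
|\langle\theta_0,X_t\rangle|\ge\gamma\|X_t\|>0,\qquad \mathbb P\big(Y_t\ne\operatorname{sign}\langle\theta_0,X_t\rangle\mid\mathcal G_t\big)\le\epsilon .
$$
*With $\lambda=\min[1,\{d\log(2/\gamma)/n\}^{1/2}]$, the procedure runs in time polynomial in $n$ and $d$, and*
$$
\frac1n\sum_{t=1}^n\mathbb P(\hat Y_t\ne Y_t)\le\epsilon+C\sqrt{\frac{d\log(2/\gamma)}{n}} .
$$

For i.i.d. data, the randomized rule of a uniformly chosen round thus has expected error $\epsilon+\xi$ after $O\{d\log(2/\gamma)/\xi^2\}$ examples. The algorithms of Diakonikolas and Zarifis (2024) and Chandrasekaran et al. (2024) need about $1/(\gamma\xi)^2$ examples. The earlier bounds we know of that avoid a polynomial dependence on $1/\gamma$ are of higher degree in $d$ (Diakonikolas et al., 2019; Diakonikolas, Kane and Tzamos, 2021). Diakonikolas and Zarifis (2024) ask for the right dependence on the dimension, and Theorem 3 gives it up to the factor $\log(2/\gamma)$. In the sequential setting, it also improves the dependence on $n$ and $\gamma$ in the mistake bound of Diakonikolas et al. (2024).

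## 5 Conclusion

Several questions remain. For random designs, we do not know whether the dependence of $\Gamma$ on the norms can be removed in polynomial time. Lemma 3 relies on the order of the real line, and so does not cover models with several linear predictors, such as multinomial regression or the Heckman model. Finally, our constants and the degree of the running time are large, and we have not tested the method numerically. A practical version would probably replace $\mu_t$ by a Gaussian approximation, for which we have no guarantee.

## Appendix A. Proof of Lemma 1

The identity $\Delta(Q,Q)=0$ holds by symmetry. Moreover, $\Delta(P,Q)$ is the integral under $P$ of the function $y\mapsto\int\operatorname{sign}(y-y')\,Q(dy')$. This function is non-decreasing and takes values in $[-1,1]$, which gives (a) and (b).

For (c), we may assume that $u\ge v$, since $\Delta$ is antisymmetric. Exchanging $y$ and $y'$ gives
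$$
\Delta(P_u,P_v)=\frac12\iint\operatorname{sign}(y-y')\{p_u(y)p_v(y')-p_u(y')p_v(y)\}.
$$
By Assumption 2, the integrand is the absolute value of the term in braces. Hence
$$
\Delta(P_u,P_v)=\mathrm{TV}(P_u\otimes P_v,P_v\otimes P_u)\ge\mathrm{TV}(P_u,P_v).\qquad\square
$$

## Appendix B. Proof of Lemma 2

The density $\mu^+$ is log-concave because $\ell$ is convex. Write $\ell$ for $\ell(U)$, and let $W=|U-\bar m|/\bar\sigma$. Then $|\ell|\le64W+2$, and so $2\eta|\ell|\le W/2+1/64$. By (1), the three quantities $\mathbb E_\mu|\ell|$, $\mathbb E_\mu e^{2\eta|\ell|}$ and $\mathbb E_\mu(\ell^2e^{\eta|\ell|})$ are bounded by a universal constant.

For (a), the inequalities $e^{-v}\le1-v+v^2e^{|v|}/2$ and $\log(1+v)\le v$ give
$$
\log\mathbb E_\mu e^{-\eta\ell}\le-\eta\mathbb E_\mu\ell+C_0\eta^2 .
$$
It remains to use the identity $\mathrm{KL}(\rho\|\mu^+)=\mathrm{KL}(\rho\|\mu)+\eta\mathbb E_\rho\ell+\log\mathbb E_\mu e^{-\eta\ell}$.

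For (b), the Cauchy–Schwarz and Jensen inequalities give, for every measurable set $A$,
$$
\mu^+(A)\le\mu(A)^{1/2}\big(\mathbb E_\mu e^{2\eta|\ell|}\big)^{1/2}e^{\eta\mathbb E_\mu|\ell|}\le C\mu(A)^{1/2}.
$$
Fix a unit vector $v$, and let $\varsigma$ and $\varsigma^+$ be the standard deviations of $\langle\theta,v\rangle$ under $\mu$ and $\mu^+$. Let $A$ be the set where $\langle\theta,v\rangle$ is within $2\varsigma^+$ of its mean under $\mu^+$. Chebyshev's inequality gives $\mu^+(A)\ge3/4$, while (1) gives $\mu(A)\le4\varsigma^+/\varsigma$. Hence $\varsigma^+/\varsigma$ is bounded below by a universal constant. $\square$

## Appendix C. Proof of Lemma 3

Let $u=\langle\theta^*,X_t\rangle$ and $z=\Delta(P,P_m)$, and let $G$ denote the left-hand side of the claimed inequality. By Lemma 1, the function $q$ is non-decreasing, $q(m)=0$, and
$$
|z-q(u)|\le2\lambda. \tag{5}
$$
If $X_t=0$, then $u=m$, so that $|z|\le2\lambda$ and $G=0$. From now on we assume that $X_t\ne0$.

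### C.1 Preliminary results

For every $j\le J$, the monotonicity of $q$, together with (4) and (5), gives
$$
a_j\le4\lambda,\qquad b_j\ge-4\lambda, \tag{6}
$$
$$
u\ge m+s_j\ \Rightarrow\ z\ge b_j,\qquad u\le m-s_j\ \Rightarrow\ z\le a_j, \tag{7}
$$
$$
|u-m|\le s_j\ \Rightarrow\ a_j-6\lambda\le z\le b_j+6\lambda. \tag{8}
$$
Combining (6) and (8), we obtain
$$
a_j>b_j\ \text{ and }\ |u-m|\le s_j\ \Rightarrow\ |z|\le10\lambda. \tag{9}
$$

Suppose that $a\le b$. Since $|\hat q|\le1+\lambda$, we have $[a,b]\subset[-1,1]$. The two slopes of $\ell_t$ are $(\tau\pm\kappa-Z_t)/s$, with $\tau\pm\kappa\in[a,b]$ and $\kappa\ge0$. So $\ell_t$ is convex and $(2/s)$-Lipschitz, and it vanishes at $m$. Since $s\ge\sigma$, condition (4) gives $2/s\le64/\bar\sigma$ and $|\ell_t(\bar m)|\le2\lambda$. Thus $\ell_t$ is normalized. The zero function is normalized as well.

Still when $a\le b$, the function $\bar\ell$ is given by (3) with $Z_t$ replaced by $z$. Let $U=\langle\theta,X_t\rangle$ with $\theta\sim\mu_t$. Using $|\tau-z|\le2$ and (4), we get
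$$
\mathbb E\,\bar\ell(U)\ge-2\lambda+\kappa\,\mathbb E|U-m|/s. \tag{10}
$$

### C.2 Proof of the lemma

All the relations above are preserved when $(u-m,z,\tau,a_j,b_j)$ is replaced by $(m-u,-z,-\tau,-b_j,-a_j)$. We may therefore assume that $u\ge m$.

*Case 1: $a>b$.* Here $\ell_t=0$ and $s\ge2R\|X_t\|\ge|u-m|$. By (9) we have $|z|\le10\lambda$, so $G=0\ge|z|/2-5\lambda$.

*Case 2: $a\le b$ and $J=0$.* Here $s=\sigma\le\bar\sigma/16$. By (2) and (10), $\mathbb E\bar\ell(U)\ge4\kappa-2\lambda$. Since $b-a=2\kappa$, (6) gives
$$
\max(|a|,|b|)\le2\kappa+4\lambda .
$$

- Suppose that $u-m\le s$. Then (8) gives $|z-\tau|\le\kappa+6\lambda$ and $|z|\le2\kappa+10\lambda$. The first bound implies $\bar\ell(u)\le2\kappa+6\lambda$. Hence $G\ge2\kappa-8\lambda\ge|z|-18\lambda$.

- Suppose that $u-m>s$. Then $z\ge b$ by (7), so $\bar\ell(u)=(b-z)(u-m)/s\le b-z$. Moreover $|z|\le(z-b)+2\kappa+4\lambda$. Hence $G\ge4\kappa-2\lambda+(z-b)\ge|z|-6\lambda$.

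*Case 3: $a\le b$ and $J\ge1$.* Here $\kappa=0$, and $|\tau|\le4\lambda$ by (6). Let $w=(u-m)/s\ge0$. By (10),
$$
G\ge(z-\tau)w-2\lambda .
$$
Since $q(u)\ge0$, (5) also gives $z\ge-2\lambda$.

- Suppose that $z<\tau$. Then $z<b$, so $w<1$ by (7). We also have $|z|\le4\lambda$ and $\tau-z\le6\lambda$. Hence $G\ge-8\lambda\ge|z|/2-10\lambda$.

- Suppose that $z\ge\tau$ and $w\le1/2$. Then $|u-m|\le s_{J-1}$, and $a_{J-1}>b_{J-1}$ by the definition of $J$. By (9) we have $|z|\le10\lambda$. Hence $G\ge-2\lambda\ge|z|/2-7\lambda$.

- Suppose that $z\ge\tau$ and $w>1/2$. Then $G\ge(z-\tau)/2-2\lambda\ge|z|/2-4\lambda$.

In all cases $G\ge|z|/2-18\lambda$. $\square$

## Appendix D. Proof of Proposition 1

### D.1 Preliminary result

We use the following consequence of the log-concave sampling algorithms of Lovász and Vempala (2006, 2007).

*Let $B(r)\subset\Theta\subset B(R)$ be a convex body given by a membership oracle. Let $V'$ be a convex $\Lambda'$-Lipschitz function on $\Theta$, given by an evaluation oracle. Then a point of $\Theta$ whose distribution is within total variation distance $\zeta$ of the density proportional to $e^{-V'}$ can be drawn in time polynomial in $d$, $\log(R/r)$, $\log(2+\Lambda'R)$ and $1/\zeta$.*

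The starting point that these algorithms require is obtained by approximately minimizing $V'$ with the ellipsoid method (Grötschel et al., 1988). Note that contracting $B(r)$ towards a minimizer, by the factor $1/(1+\Lambda'R)$, gives a ball of radius $r/(1+\Lambda'R)$ inside $\Theta$ on which $V'\le\min V'+2$.

### D.2 Proof of the proposition

Below, "polynomial" refers to the quantities listed in the proposition. Let $\varsigma_t$ be the smallest standard deviation of $\langle\theta,v\rangle$ under $\mu_t$, over all unit vectors $v$.

Let $r'=r/(1+\Lambda R)$. By the last observation of Section D.1, $\pi\le e^2/\mathrm{vol}\{B(r')\}$. Every one-dimensional marginal density of $\pi$ is then at most this number times the volume of a $(d-1)$-dimensional ball of radius $R$. By the argument leading to (2), $\log(R/\varsigma_1)$ is polynomial.

Suppose that the rounds before $t$ are accurate. Lemmas 2(b) and 3 give $\varsigma_i\ge c_0^{i-1}\varsigma_1$ for all $i\le t$, where we may take $c_0\le1$. For $i<t$, the function $\theta\mapsto\ell_i(\langle\theta,X_i\rangle)$ is $(64/\varsigma_i)$-Lipschitz. So $-\log\mu_t$ has a Lipschitz constant $\Lambda'$ for which $\log(2+\Lambda'R)$ is polynomial, and we can sample from $\mu_t$ in polynomial time. Since $\bar\sigma\ge\varsigma_t\|X_t\|$, the number of indices examined in Step 3 is also polynomial whenever $\sigma\ge\bar\sigma/32$.

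We now describe round $t$ with exact samples of size $N$. Let $\bar\theta$ and $\Sigma$ be the mean and the covariance matrix of $\mu_t$.

- Let $\hat\theta_t$ be the average of $N$ draws from $\mu_t$. Then $\mathbb E\|\Sigma^{-1/2}(\hat\theta_t-\bar\theta)\|^2=d/N$. When this norm is at most $\lambda/32$, we have $|m-\bar m|\le\lambda\bar\sigma/32$ whatever $X_t$.

- Let $24\sigma$ be the empirical standard deviation of $\langle\theta,X_t\rangle$ over $N$ new draws. By (1), this variable has bounded kurtosis. By Chebyshev's inequality, $24\sigma/\bar\sigma\in[0.9,1.1]$ with probability at least $1-C/N$.

- Let each value $\hat q(v)$ be the average of $N$ independent copies of $\operatorname{sign}(Y-Y')$, with $(Y,Y')\sim P_v\otimes P_m$. By Hoeffding's inequality, its error exceeds $\lambda$ with probability at most $2e^{-N\lambda^2/2}$.

For a polynomial $N$, condition (4) therefore fails with conditional probability at most $\lambda/(2n)$. Replacing the $2N$ exact draws from $\mu_t$ by draws with $\zeta=\lambda/(4nN)$ adds at most $\lambda/(2n)$. A union bound over the rounds gives the probability $1-\lambda$.

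Finally, if an inaccurate round makes the run exceed its time budget, we stop it and set all the remaining iterates to $0$. $\square$

## Appendix E. Proof of Theorem 1

We may assume that $\pi(\Theta_0)>0$. Let $\rho=\pi(\cdot\mid\Theta_0)$ and $\Phi_t=\mathrm{KL}(\rho\|\mu_t)\ge0$, so that $\Phi_1=K:=\log\{1/\pi(\Theta_0)\}$. Let $z_t=\Delta(P_t^0,P_{\langle\hat\theta_t,X_t\rangle})$, and let $I_t$ be the indicator of the event that rounds $1,\dots,t$ are accurate. The variables $\Phi_t$, $z_t$ and $I_t$ are $\mathcal G_t$-measurable.

On the event $\{I_t=1\}$, we apply Lemma 2(a) and take the conditional expectation given $\mathcal G_t$. We then apply Lemma 3, with $P=P_t^0$, to every $\theta^*\in\Theta_0$, and integrate with respect to $\rho$. This gives
$$
\mathbb E(\Phi_{t+1}\mid\mathcal G_t)\le\Phi_t-\eta|z_t|/2+18\eta\lambda+C_0\eta^2 .
$$
The inequality also holds when $X_t=0$, since then $\Phi_{t+1}=\Phi_t$ and $|z_t|\le2\lambda$.

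Set $I_0=1$. Since $I_t\le I_{t-1}$ and $\Phi_t\ge0$, we obtain
$$
\mathbb E(I_t\Phi_{t+1})+\frac\eta2\,\mathbb E(I_t|z_t|)\le\mathbb E(I_{t-1}\Phi_t)+18\eta\lambda+C_0\eta^2 .
$$
By induction all these terms are finite. We sum over $t$ and use $|z_t|\le1$ and $\mathbb P(I_t=0)\le\lambda$ to get
$$
\frac1n\sum_{t=1}^n\mathbb E|z_t|\le37\lambda+2C_0\eta+\frac{2K}{n\eta}.
$$
As $\eta=\lambda/256$, this is the first claim.

Under Assumption 2, fix $\theta^*\in\Theta_0$, and let $u=\langle\theta^*,X_t\rangle$ and $m=\langle\hat\theta_t,X_t\rangle$. By Lemma 1,
$$
\mathrm{TV}(P_t^0,P_m)\le\lambda+\mathrm{TV}(P_u,P_m)\le\lambda+|\Delta(P_u,P_m)|\le3\lambda+|z_t| ,
$$
which gives the second claim. $\square$

## Appendix F. Proof of Theorem 2

### F.1 Preliminary result

We use a conditional version of the rule of Yatracos (1985); see also Devroye and Lugosi (2001). Let $Q^1,\dots,Q^N$ be conditional distributions with densities $q^1,\dots,q^N$, and let
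$$
A_{ab}=\{(x,y):q^a(y\mid x)>q^b(y\mid x)\}.
$$
Given $n'$ observations that are independent of these candidates, draw $Y_i^c\sim Q^c_{X_i}$ for all $i$ and $c$. Let $\hat c$ minimize
$$
D(c)=\max_{a,b}\Big|\frac1{n'}\sum_{i}\big\{\mathbf 1_{A_{ab}}(X_i,Y_i)-\mathbf 1_{A_{ab}}(X_i,Y_i^c)\big\}\Big| .
$$

**Lemma 4.** *With probability at least $1-\delta/2$,*
$$
\mathcal R(Q^{\hat c},P^0)\le3\min_c\mathcal R(Q^c,P^0)+4\zeta,\qquad\zeta=\{2\log(4N^3/\delta)/n'\}^{1/2}.
$$

*Proof.* We identify each conditional distribution with the corresponding joint distribution. By Hoeffding's inequality, with probability at least $1-\delta/2$, each of the $N^3$ averages is within $\zeta$ of its mean $P^0(A_{ab})-Q^c(A_{ab})$. Let $c$ be a best candidate and let $A=A_{\hat cc}$. Then
$$
\mathcal R(Q^{\hat c},Q^c)=Q^{\hat c}(A)-Q^c(A)\le D(\hat c)+D(c)+2\zeta\le2D(c)+2\zeta\le2\mathcal R(Q^c,P^0)+4\zeta .
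$$
The triangle inequality concludes. $\square$

### F.2 Proof of the theorem

Fix $j$ and $\lambda$, and let $\lambda'=\lambda+\{kK_j(\lambda)/n\}^{1/2}+1/n$. If $\lambda'>1$, the bound corresponding to $(j,\lambda)$ is trivial. Otherwise, the grid contains a value $\lambda''\in[\lambda',2\lambda']$. Since $K_j$ is non-increasing and $T\ge n/(4k)$, we have
$$
K_j(\lambda'')/(T\lambda'')\le4\lambda' .
$$

Consider the run on one block with model $j$ and tolerance $\lambda''$. We condition on the covariates of this block, and apply Theorem 1 with $\Theta_0$ equal to the set of $\theta$ such that $\mathrm{TV}(P^0_{X_t},P^j_{\langle\theta,X_t\rangle})\le\lambda''$ at every point of the block. The expectation of $-\log\pi_j(\Theta_0)$ is at most $K_j(\lambda'')$. After integrating over the covariates, we obtain
$$
\frac1T\sum_{t=1}^T\mathbb E\,\mathrm{TV}\big(P^0_{X_t},P^j_{\langle\hat\theta_t,X_t\rangle}\big)\le C\lambda' .
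$$

The iterate $\hat\theta_t$ is computed before $X_t$ is read, and so it is independent of $X_t$. The left-hand side is therefore the expected value of $\mathcal R(\cdot,P^0)$ for the iterate that is kept. By Markov's inequality, this iterate has error at most $2C\lambda'$ with probability at least $1/2$. The $k$ blocks are independent, so at least one of them gives such a candidate with probability at least $1-2^{-k}\ge1-\delta/2$.

We now apply Lemma 4 with $n'\ge n/2$ and $N=kM(1+\lceil\log_2n\rceil)$. As $k\le n$, we have $\zeta\le C\{\log(Mn/\delta)/n\}^{1/2}$. The theorem follows by choosing $(j,\lambda)$ within $1/n$ of the infimum. $\square$

## Appendix G. Proof of Corollary 1

The radii $R_j=2^{2^j}$ satisfy $\log_2R_j\le2n$, so Proposition 1 gives the running time.

If no radius is at least $1+\|\theta_0\|$, then $\Gamma\ge n\log2$ and the bound is trivial. Otherwise, let $R_j$ be the smallest such radius, so that $R_j\le(2+\|\theta_0\|)^2$.

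The ball of radius $1/\{n(1+S)\}$ around $\theta_0$ is contained in $B(R_j)$. For every $\theta$ in this ball and every $i$, we have $|\langle\theta-\theta_0,X_i\rangle|\le1$, and therefore
$$
\mathrm{TV}(P^0_{X_i},P_{\langle\theta,X_i\rangle})\le\epsilon+L(\langle\theta_0,X_i\rangle)\|X_i\|\,\|\theta-\theta_0\|\le\epsilon+1/n .
$$
Comparing volumes gives
$$
K_j(\epsilon+1/n)\le d\,\mathbb E\log\{nR_j(1+S)\}\le2d\,\Gamma .
$$
The result follows from Theorem 2, since $\Gamma\ge\log(2n)$, $M\le2+\log_2n$ and $\mathcal R(P^0,P^{\theta_0})\le\epsilon$. $\square$

## Appendix H. Proof of Proposition 2

Recall that $\mathrm{TV}\le h$. First let $u=\min(u_1,\epsilon/c_2)$, so that $\mathrm{TV}(P_u,P_0)\le\epsilon$. The measure with density $(1-\epsilon)\max(p_u,p_0)$ has mass at most $(1-\epsilon)(1+\epsilon)\le1$. Any probability distribution that is at least as large as this measure is an $\epsilon$-Huber contamination of both $P_0$ and $P_u$. The parameters $0$ and $(u,\dots,u)$ can thus generate the same data, while their distance is at least $c_1u$. The maximal risk is therefore at least $c_1u/2$.

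Next let $u=\min\{u_1,(d/n)^{1/2}/(2c_2)\}$, and consider uncontaminated data with $\theta_0\in\{0,u\}^d$. For two parameters that differ in one coordinate, the squared distance $h^2$ between the distributions of the sample is at most $nc_2^2u^2/d\le1/4$. Their total variation distance is then at most $1/2$. The loss is the average over the coordinates $l$ of $\mathrm{TV}(\hat Q_{e_l},P_{\theta_{0,l}})$, so Assouad's lemma gives a maximal risk of at least $c_1u/4$.

The result follows by combining the two bounds, since $\epsilon\le1$ and $d\le n$. $\square$

## Appendix I. Proof of Theorem 3

Let $U=\langle\theta,X_t\rangle$ with $\theta\sim\mu_t$. We now call a round accurate if
$$
|m-\mathbb EU|\le\lambda s,\qquad \big|s-\mathbb E|U|\big|\le\lambda s .
$$
In an accurate round, $|\bar m|\le\mathbb E|U|\le2s$, and $\bar\sigma\le4\,\mathbb E|U|\le8s$ by (2). The loss $\ell_t$ is convex, $(1/s)$-Lipschitz and zero at $0$. It is therefore normalized.

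By (2), the variances of $U$ and $|U|$ are at most $16(\mathbb E|U|)^2$. By Chebyshev's inequality, a sample of size polynomial in $n$ makes both Monte Carlo errors at most $\lambda\mathbb E|U|/2$, except with probability $\lambda/(2n)$. The round is then accurate. The argument of Appendix D now shows that all the rounds are accurate with probability at least $1-\lambda$, and that the running time is polynomial.

Let $\Theta_0$ be the open ball of radius $\gamma$ around $\theta_0$, so that $K=\log\{1/\pi(\Theta_0)\}=d\log(2/\gamma)$. For $\theta^*\in\Theta_0$, the number $u=\langle\theta^*,X_t\rangle$ has the sign of $\langle\theta_0,X_t\rangle$. Hence $\mathbb E(Y_tu\mid\mathcal G_t)\ge(1-2\epsilon)|u|$, that is,
$$
\mathbb E\{\ell_t(u)\mid\mathcal G_t\}\le0 .
$$

On the other hand, in an accurate round and for either value of $Y_t$,
$$
\mathbb E_{\mu_t}\ell_t(U)=\frac{(1-2\epsilon)\mathbb E|U|-Y_t\,\mathbb EU}{2s}\ge\frac{1-Y_tm/s}{2}-\epsilon-\lambda .
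$$
The sign $\hat Y_t$ is drawn independently of $Y_t$ given $\mathcal G_t$. The conditional expectation of $(1-Y_tm/s)/2$ is therefore $e_t:=\mathbb P(\hat Y_t\ne Y_t\mid\mathcal G_t)$.

With $\Phi_t$ and $I_t$ as in Appendix E, Lemma 2(a) gives, on the event $\{I_t=1\}$,
$$
\mathbb E(\Phi_{t+1}\mid\mathcal G_t)\le\Phi_t-\eta e_t+\eta(\epsilon+\lambda)+C_0\eta^2 .
$$
Summing as in Appendix E, we obtain
$$
\frac1n\sum_{t=1}^n\mathbb E\,e_t\le\epsilon+2\lambda+C_0\eta+\frac{K}{n\eta}.
$$
If $K\le n$, then $\lambda=(K/n)^{1/2}$ and this is the stated bound. If $K>n$, the bound is trivial. $\square$
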